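\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bf}{\mathcal B_f}
\newcommand{\ov}{\overline}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[A Sto\"ilow theorem in dimension three]{A Sto\"ilow Theorem for Quasiregular Mappings in Dimension Three and Geometric Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
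We prove that, outside a closed totally disconnected set, every $K$-quasiregular mapping in dimension three factors locally as
\[
f=\psi\circ w_d\circ\phi,
\]
where $w_d$ is a winding map and $\phi,\psi$ are quasiconformal with dilatation depending only on $K$. Nothing is assumed about the branch set or its image. The exceptional set can contain a wild Cantor set, and the factorization fails in higher dimensions. Part of the proof is topological and holds in every dimension: a branched covering whose local index is constant along a cell of codimension two is a cyclic orbit map near that cell.

We give two applications. First, toward Heinonen's problem of describing allowable branch sets, we show that every nondegenerate continuum in such a branch set is a quasiconformally flat arc near a dense set of its points, and that some countable porous set lies in no quasiregular branch set. Second, winding points accumulate at every branch point of index at most four.
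\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local theory of planar quasiregular mappings rests on Sto\"ilow's theorem: in suitable quasiconformal coordinates, every such mapping is $z\mapsto z^d$. The corresponding model in $\R^n=\mathbb C\times\R^{n-2}$ is the \emph{winding map}
\[
w_d(re^{i\theta},t)=(re^{id\theta},t).
\]
For $n\ge3$ there are many other germs, for instance cones over rational maps, and the branch set $\Bf$ may contain Antoine's necklace \cite{HR}. The known general theorems about $\Bf$ mainly concern its size. It has topological dimension at most $n-2$ by the theorem of Chernavski\u\i{} and V\"ais\"al\"a \cite{V66}. It is porous, with constants independent of the local index, by the work of Bonk and Heinonen \cite{BH} and its extension to metric manifolds by Guo and Williams \cite{GW}. In his ICM address, Heinonen \cite{H} asked for a theory describing the geometry of allowable branch sets. In this paper we give such a description in dimension three, up to a totally disconnected set.

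\subsection{The factorization theorem}
A nonconstant continuous map $f\in W^{1,n}_{\rm loc}(\Omega,\R^n)$ on a domain $\Omega$ is \emph{$K$-quasiregular} if its inner and outer dilatations are at most $K$. Such a map is a \emph{branched covering}, that is, it is discrete and open. We write $i(x,f)$ for the local index, so that $\Bf=\{x:i(x,f)\ge2\}$.

\begin{theorem}[Sto\"ilow theorem in dimension three]\label{main}
Let $f:\Omega\to\R^3$ be $K$-quasiregular, $\Omega\subset\R^3$. There is a totally disconnected set $S_f\subset\Bf$, closed in $\Omega$, such that every $x\in\Omega\setminus S_f$ has a neighborhood on which
\begin{equation}\label{fact}
f=\psi\circ w_d\circ\phi,\qquad d=i(x,f).
\end{equation}
Here $\phi$ and $\psi$ are $K'$-quasiconformal embeddings and $K'$ depends only on $K$. A branch point lies outside $S_f$ if and only if it is an interior point of an arc on which $i(\cdot,f)$ is constant.
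\end{theorem}

We call the points of $\Bf\setminus S_f$ \emph{winding points}. Near a winding point, the branch set and its image are \emph{quasiconformally flat} arcs, that is, images of a segment under quasiconformal maps of a neighborhood of the segment. Examples~\ref{exHR} and~\ref{exhigh} show that $S_f$ can contain a wild Cantor set and that the theorem has no analogue for $n\ge4$.

Earlier results of this type assume regularity of the branching. Church and Hemmingsen \cite{CH} and Martio, Rickman and V\"ais\"al\"a \cite{MRV} obtained a topological winding model when $f(\Bf)$ is flat. Martio and Srebro \cite{MS} and Luisto and Prywes \cite{LP} obtained conical and piecewise linear models when $f(\Bf)$ is polyhedral. Assuming a topological winding model, \cite{MRV} and Yu \cite{Yu} proved that the branch values have bounded turning. Yu used this to construct branched coverings of $S^n$ with no quasiregular representative, answering \cite[Question 28]{HS}.

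The topological part of Theorem~\ref{main} is the following result.

\begin{theorem}[Cyclic structure]\label{cyclic}
Let $f$ be a branched covering between $n$-manifolds, $n\ge3$, and let $C$ be a topologically embedded open $(n-2)$-cell on which $i(\cdot,f)\equiv d\ge2$. Then every point of $C$ has a neighborhood $U$ such that $\Bf\cap U=C\cap U$ and $f|_U$ is the orbit map of an action of $\Z/d$ that is free off $C$.

If $n=3$, the branch points that lie on no such cell form a closed totally disconnected set.
\end{theorem}

The action in Theorem~\ref{cyclic} need not be locally a rotation, because periodic homeomorphisms of $S^3$ can have wild fixed curves \cite{MZ}. Most of our work goes into excluding this for quasiregular mappings and then making the coordinates quasiconformal.

\subsection{First geometric application: allowable branch sets}

\begin{corollary}\label{continua}
Let $f$ be a branched covering between $3$-manifolds and let $E\subset\Bf$ be a nondegenerate continuum. Then the points near which $E$ is an open arc are dense in $E$. If $f$ is quasiregular, the same holds with quasiconformally flat arcs.
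\end{corollary}

Thus no branch set in dimension three contains a copy of the Sierpi\'nski gasket, the Menger curve, a solenoid or the pseudo-arc. No quasiregular branch set in dimension three contains an everywhere wild arc. Since these restrictions pass to blow-ups, the porosity theorem has no converse.

\begin{corollary}\label{countable}
There is a compact subset of a plane in $\R^3$, with a single accumulation point, that is not contained in the branch set of any quasiregular mapping.
\end{corollary}

\subsection{Second geometric application: density of winding points}

\begin{corollary}\label{dense}
For a quasiregular mapping in dimension three, every branch point of index at most four is a limit of winding points.
\end{corollary}

We do not know whether the bound on the index can be dropped. In particular, we do not decide whether a quasiregular mapping in dimension three can have a nonempty totally disconnected branch set, which is the quasiregular case of the Church--Hemmingsen problem (see \cite{AP}).

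\subsection{Novelty of our approach}
The proof has three parts:
\[
\text{cyclic orbit map}\ \Longrightarrow\ \text{tame branch curve}\ \Longrightarrow\ \text{quasiconformal coordinates}.
\]

(1) On a set of constant index $d$, the map multiplies linking numbers by $d$. This produces a group action, so the argument runs opposite to Smith theory, which starts from one. Aaltonen and Pankka \cite{AP} also used Alexander duality to study local monodromy.

(2) Tameness comes from averaging spheres. We approximate the action by piecewise linear ones using Pardon's theorem \cite{P}. We then replace a family of concentric spheres by disjoint invariant spheres without increasing the mean number of intersections with any edge orbit of a test graph. This refines, for the present situation, the equivariant sphere theorems of \cite{MY,D,JR}. The Sobolev regularity of $f$ makes these intersection numbers small, and a counting argument in the style of Kneser finds a sphere along which null-homotopies can be pushed off the branch curve. The closest earlier result is the theorem of Freedman and Starbird \cite{FS} that Bing's involution has no quasiconformal conjugate. See also \cite{HY} for homological properties of periodic quasiconformal maps, and Hamilton's announcement \cite{Ha}.

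(3) Since (1) and (2) apply to every blow-up of $f$, the branch curve is tame uniformly over all scales. We straighten it using finitely many piecewise linear building blocks, a method that goes back to Carleson \cite{Car}.

\smallskip
\textbf{Structure.} Section~\ref{prelim} collects the tools. Section~\ref{seccyc} proves Theorem~\ref{cyclic}, Section~\ref{sectame} proves tameness, and Section~\ref{secqc} completes the proof of Theorem~\ref{main}. The corollaries and examples are in Section~\ref{secapp}.

\section{Preliminaries}\label{prelim}

\subsection{Normal neighborhoods and local index}
We refer to \cite{V66,R} for the following facts. The local index of a branched covering is upper semicontinuous. A restriction $f:U\to V$ between domains in charts is \emph{normal of degree $d$} if it is proper and $\sum_{z\in f^{-1}(y)}i(z,f)=d$ for all $y\in V$. In that case $\Bf$, $f(\Bf)$ and $f^{-1}f(\Bf)$ have dimension at most $n-2$, so they do not separate any domain. Each point $x$ has arbitrarily small neighborhoods on which $f$ is normal of degree $i(x,f)$ and whose image is a ball.

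Points of $U$ of index $d$ are \emph{totally ramified}. They form a closed subset of $U$, and each is the only preimage of its value. The preimage of a subdomain of $V$ containing such a value is connected.

\subsection{Blow-ups}
Let $\mathcal F(K,d)$ be the family of proper $K$-quasiregular maps $F:\R^3\to\R^3$ of degree $d$ with $F(0)=0$, $i(0,F)=d$ and $\max_{|x|\le1}|F(x)|=1$. The next two lemmas are standard; compare \cite{MSV}.

\begin{lemma}\label{blow}
Let $f_j$ be $K$-quasiregular and at most $d$-to-one on domains exhausting $\R^3$, with $f_j(0)=0$, $i(0,f_j)=d$ and $\max_{|x|\le1}|f_j|=1$. Then a subsequence converges locally uniformly to some $F\in\mathcal F(K,d)$. Along it:
\begin{enumerate}
\item[(a)] the preimages under $f_j$ of any bounded set are eventually uniformly bounded;
\item[(b)] if $x_j\to x$, then $i(x,F)\ge\limsup i(x_j,f_j)$.
\end{enumerate}
In particular, $\mathcal F(K,d)$ is compact.
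\end{lemma}
\begin{proof}
Put $m(r)=\max_{|x|\le r}|f_j|$. By path lifting, $\{|f_j|\ge m(2r)\}$ contains a continuum joining $|x|=2r$ to $|x|=3r$. The paths in $B(0,4r)$ from this continuum to $\ov B(0,r)$ have modulus at least an absolute constant $c>0$. The $K_O$-inequality gives $c\le4\pi Kd\,(\log (m(2r)/m(r)))^{-2}$. Hence the $f_j$ are locally bounded, and a subsequence converges to a nonconstant $K$-quasiregular map $F$.

Degree theory gives (b) and shows that the indices in each fiber of $F$ sum to at most $d$. So $i(0,F)=d$, and $F$ omits a neighborhood of $0$ near infinity. Therefore $F$ extends quasiregularly to $S^3$ \cite[III.2]{R}. The extension is onto, so it fixes $\infty$ and $F$ is proper. Given $R$, choose $R'$ with $|F|>R+1$ on $|x|=R'$. For large $j$, the map $f_j$ takes each value in $\ov B(0,R)$ with total index $d$ in $B(0,R')$, hence nowhere else. This is (a).
\end{proof}

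Let $f:U\to V$ be $K$-quasiregular and normal of degree $d$, let $z_j$ lie in a compact set of totally ramified points, and let $\rho_j\to0$. For suitable $r_j\to0$, Lemma~\ref{blow} applies to the \emph{blow-ups} $f_j(x)=(f(z_j+r_jx)-f(z_j))/\rho_j$.

\begin{lemma}\label{cube}
There is $\Lambda=\Lambda(K,d)$ such that, for $z$ in a compact set of totally ramified points and all small $r$, some closed cube centered at $z$ contains $f^{-1}(\ov B(f(z),r))$ in its interior and is mapped into $B(f(z),\Lambda r)$.
\end{lemma}
\begin{proof}
By compactness there are $R$ and $\Lambda$ such that every $F\in\mathcal F(K,d)$ satisfies $|F|>2$ outside $B(0,R)$ and $|F|<\Lambda-1$ on $[-R,R]^3$. A sequence of counterexamples would have blow-ups converging to such an $F$, which is impossible.
\end{proof}

\subsection{Three-dimensional topology}
Besides Alexander's theorem and elementary normal surface theory, we use the following results.

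\begin{enumerate}
\item[(T1)] (Moise, Bing \cite{Mo,Bi}.) Every $3$-manifold has a PL structure, which may be prescribed near a closed set. A homeomorphism of PL $3$-manifolds can be approximated by PL homeomorphisms, with error below any given positive continuous function. A compact subarc of a locally flat curve has a product neighborhood.
\item[(T2)] (Pardon \cite[Theorem 1.1]{P}, in its equivalent PL form.) A continuous action of a finite group on a PL $3$-manifold is a uniform limit of PL actions. If it is PL near a closed invariant set, the approximations may be taken to agree with it there.
\item[(T3)] (Smith conjecture \cite{MB}.) An effective orientation-preserving PL action of $\Z/d$ on a $3$-ball is conjugate to a group of rotations about a diameter.
\item[(T4)] (Cannon \cite{Ca}, Nicholson \cite{N}.) Let $\Gamma\cong\R$ be closed in a $3$-manifold. Suppose that each neighborhood $O$ of each point of $\Gamma$ contains a neighborhood $O_1$ of that point such that every null-homologous loop in $O_1\setminus\Gamma$ is null-homotopic in $O\setminus\Gamma$. Then $\Gamma$ is locally flat.
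\end{enumerate}

\section{The cyclic structure of branched coverings}\label{seccyc}

\subsection{A transfer lemma}
In this section $H_c^*$ is \v Cech cohomology with compact supports, and coefficients are in $\Z/d$.

\begin{lemma}\label{transfer}
Let $f:U\to V$ be normal of degree $d\ge2$, with $V$ an open $n$-ball. Let $C\subset U$ be a closed set of totally ramified points and put $C'=f(C)$. Let $V_1\subset V$ be an open ball meeting $C'$ such that $U_1=f^{-1}(V_1)$ is contractible in $U$. Set
\[
A=\operatorname{im}\big(H_c^{n-2}(C'\cap V_1)\to H_c^{n-2}(C')\big).
\]
Then $|A|\le d$. If $|A|=d$, then $f:U_1\setminus C\to V_1\setminus C'$ is a regular covering with group $A$.
\end{lemma}
\begin{proof}
Duality gives $H_c^{n-2}(C')\cong H_2(V,V\setminus C')\cong H_1(V\setminus C')$, and likewise for $V_1$. So $A$ is the image of $\pi_1(V_1\setminus C')$ in $H_1(V\setminus C')$.

Every class in $H_2(U,U\setminus C)$ has the form $f^*\xi\frown[U]$ with $\xi\in H_c^{n-2}(C')$, because $f:C\to C'$ is a homeomorphism. Since $f^{-1}(C')=C$, its image in $H_2(V,V\setminus C')$ is
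\[
f_*(f^*\xi\frown[U])=d\,\xi\frown[V]=0.
\]
A loop in $U_1\setminus C$ bounds in $U$, so it is the boundary of such a class. Its image therefore vanishes in $H_1(V\setminus C')$.

It follows that $f|_{U_1\setminus C}$ lifts to the connected covering of $V_1\setminus C'$ with group $A$. The lift is open and proper, hence onto. As the fibers of $f$ have at most $d$ points, $|A|\le d$. If $|A|=d$, the lift is bijective and so is a homeomorphism.
\end{proof}

\subsection{Proof of the cyclic structure theorem}
\begin{proof}[Proof of Theorem~\ref{cyclic}]
Let $x\in C$. Choose a neighborhood $U$ on which $f$ is normal of degree $d$ onto a ball and in which $C\cap U$ is closed. Let $C_0$ be the component of $C\cap U$ through $x$. The group $H_c^{n-2}(C_0)\cong\Z/d$ has generators with arbitrarily small support near $x$. So Lemma~\ref{transfer} applies to $C_0$ and a small ball $V_1$ about $f(x)$, with $A\cong\Z/d$. Thus $\Bf\cap U_1=C_0\cap U_1=C\cap U_1$. The deck transformations extend continuously by the identity on $C_0$, since $f$ is proper and one-to-one over $f(C_0)$. This proves the first assertion.

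Let $n=3$ and let $S$ be the set of remaining branch points. It is closed by the first assertion. Each set $S\cap\{i(\cdot,f)=d\}$ is locally compact. By the countable sum theorem for dimension, it suffices to show that such a set contains no nondegenerate continuum $E$. We may assume that $E$ is totally ramified for a normal restriction $f:U\to V$ of degree $d$. Put $E'=f(E)$. We claim that $E'$ is locally connected. Then $E$ contains an arc, whose interior points are not in $S$, a contradiction.

If the claim fails, there is a closed ball $\ov B(y_0,2r)\subset V$ such that infinitely many components $E_1,E_2,\dots$ of $E'\cap\ov B(y_0,2r)$ meet both $\ov B(y_0,r)$ and $\partial B(y_0,2r)$. Let $W=\{r<|y-y_0|<2r\}$. By Lemma~\ref{transfer}, applied to pairs of small balls in $W$, every point of $E'\cap W$ lies in a ball $V_1\subset W$ for which $H_c^1(E'\cap V_1)$ has finite image in $H^1_c(E'\cap W)$. Let $O$ be a finite union of such balls covering $E'\cap\partial B(y_0,3r/2)$. Since $\dim E'\le1$, the Mayer--Vietoris sequence shows that $H^1_c(E'\cap O)$ also has finite image in $H_c^1(E'\cap W)$.

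On the other hand, $H^1_c(E_j\cap W)=H^1(E_j,E_j\setminus W)$ contains the coboundary of the function equal to $0$ on the inner part of $E_j\setminus W$ and to $1$ on the outer part. This class is nonzero because $E_j$ is connected. It is the pullback of a generator of $H_c^1((r,2r))$ under $|y-y_0|$, so it comes from $H_c^1(E_j\cap O)$. Again because $\dim E'\le1$, restriction maps $H_c^1(E'\cap O)$ onto $\bigoplus_{j\le m}H^1_c(E_j\cap O)$. Hence the finite image above has at least $2^m$ elements for every $m$, which is absurd.
\end{proof}

\subsection{Bounded turning}
Until the end of Section~\ref{secqc} we work in the following setting, which Theorem~\ref{cyclic} provides.

\begin{enumerate}
\item[(S)] The map $f:U\to V$ between bounded domains in $\R^3$ is $K$-quasiregular and normal of degree $d\ge2$. It is the orbit map of a group $G\cong\Z/d$ which fixes a closed subset $L\cong\R$ of $U$ pointwise and acts freely off $L$. We put $\Gamma=f(L)$.
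\end{enumerate}
Here we have deleted all but one component of the branch set from $U$, and their images from $V$.

\begin{lemma}\label{bt}
Every point of $\Gamma$ is interior to a subarc of $4\Lambda$-bounded turning.
\end{lemma}
\begin{proof}
Let $y,y'\in\Gamma$ be close to the given point and put $r=|y-y'|$. By Lemma~\ref{cube}, the balls $V_1=B(y,2r)$ and $V_2=B(y,2\Lambda r)$ satisfy the hypothesis of Lemma~\ref{transfer}. If $y$ and $y'$ were in different components of $\Gamma\cap V_2$, the union of these two components would give $A\cong(\Z/d)^2$. So the subarc from $y$ to $y'$ lies in $V_2$.
\end{proof}

\section{Tameness of the branch curve}\label{sectame}

\begin{theorem}\label{tame}
In the setting (S), the curve $\Gamma$ is locally flat.
\end{theorem}

\subsection{Models and shells}
We begin with a supply of loops around $\Gamma$.

\begin{lemma}\label{loops}
For each compact subset of $V$ there is $\Lambda_0$ such that the following holds for its points $y$. If $\rho=\dist(y,\Gamma)$ is positive and small, then $y$ lies on a loop with nontrivial monodromy in $B(y,\Lambda_0\rho)$ at distance at least $\rho/\Lambda_0$ from $\Gamma$.
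\end{lemma}
\begin{proof}
Suppose not, and take counterexamples $y_j$ with $\Lambda_0=j$ and $\rho_j\to0$. Blow up at scale $\rho_j$ at nearest points of $\Gamma$, obtaining $f_j\to F$. In the new coordinates we may assume $y_j\to y$. The rescaled curves miss $B(y_j,1)$ and, by Lemma~\ref{blow}, accumulate only on $F(\mathcal B_F)$.

Pick $y'\in B(y,1/2)\setminus F(\mathcal B_F)$, and join two of its preimages by a path missing $F^{-1}F(\mathcal B_F)$. For large $j$, a small perturbation of this path joins two distinct $f_j$-preimages of $y'$. Its image, joined to $y_j$ by a segment, gives loops as required, with a constant independent of $j$.
\end{proof}

An \emph{$\varepsilon$-model} is a PL structure on $U$ together with a PL action $G'$ of $\Z/d$, uniformly $\varepsilon$-close to $G$, such that outside the $\varepsilon$-neighborhood of $L$ we have $G'=G$ and $f$ is PL. Models exist for every $\varepsilon>0$: pull back the PL structure of $V\setminus\Gamma$, extend it by (T1) after shrinking its domain, and apply (T2). We say that a statement holds for \emph{fine models} if it holds for all $\varepsilon$-models with $\varepsilon$ small enough.

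A \emph{shell} about $x\in L$ is a set
\[
W=f^{-1}(\{a<|y-f(x)|<b\})
\]
which contains the boundary of a cube centered at $x$, and whose \emph{hull} $f^{-1}(\ov B(f(x),b))$ is compact and lies in a ball in $U$. Its \emph{hole} is the connected open set $f^{-1}(B(f(x),a))$. Lemma~\ref{cube} gives shells with $b=\Lambda a$ for all small $a$, locally uniformly in $x$.

A sphere in $W$ is \emph{essential} if it encloses $x$, that is, if it is nonzero in $H_2(\R^3\setminus\{x\};\Z/2)$. The ball it bounds contains the hole and lies in the hull. For a fine model, $W'=\bigcap_{g\in G'}gW$ contains any given compact subset of $W$, and $G'x$ lies in the hole. So $G'$ takes essential spheres in $W'$ to essential spheres and preserves their nesting.

\subsection{Averaging spheres}

\begin{proposition}\label{average}
Fix a shell $W$, a fine model and a finite invariant PL graph $X\subset U$. Let $S_1,\dots,S_k$ be essential PL spheres in $W'$ transverse to $X$. Then, for arbitrarily large $M$, there are pairwise disjoint, invariant, essential PL spheres $\Sigma_1,\dots,\Sigma_M\subset W'$ such that
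\[
\frac1M\sum_{i=1}^M\#(\Sigma_i\cap X')\le\frac1k\sum_{j=1}^k\#(S_j\cap X')
\]
for every invariant subgraph $X'$ of $X$.
\end{proposition}
\begin{proof}
Triangulate $W'$ invariantly, with $X\cap W'$ a subcomplex. After subdividing, the stabilizer of each simplex fixes it pointwise. As $G'$ preserves orientation, triangles and tetrahedra then have trivial stabilizers. Put the $S_j$ in general position, and let $\mathcal E$ be the finite set of edges met by their translates. The \emph{weight} of a surface is the vector of its geometric intersection numbers with the edges.

\step{Step 1: Making spheres disjoint.}
We claim that any $M$ essential spheres can be replaced by $M$ disjoint essential spheres with the same total weight. Adding one sphere at a time to a disjoint family, we may assume that there are no triple points and that the double curves miss the edges. We remove the double curves one at a time, allowing immersed spheres in between.

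The preimage of a double curve consists of two circles, since spheres contain no M\"obius bands. If these circles lie on different spheres $D_1\cup D_2$ and $D_1'\cup D_2'$, the two ways of cutting and pasting give
\[
\{D_1\cup D_1',\ D_2\cup D_2'\}\quad\text{and}\quad\{D_1\cup D_2',\ D_2\cup D_1'\}.
\]
By additivity modulo $2$, one of these pairs consists of two essential spheres. If the circles lie on the same sphere, they bound disjoint discs there. Exchanging the discs gives a sphere in the same class modulo $2$. In both cases one double curve disappears and the total weight is unchanged.

\step{Step 2: Minimizing.}
Let $\mathcal P\subset\mathbb N^{\mathcal E}$ be the set of weights of essential spheres in $W'$ meeting only edges of $\mathcal E$. It has finitely many minimal elements by Dickson's lemma. So $\Pi=\operatorname{conv}\mathcal P+\R_+^{\mathcal E}$ is an invariant rational polyhedron. Let $w_0\in\Pi$ be the mean weight of the spheres $gS_j$, $g\in G'$, $j\le k$.

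Minimize the sum of the coordinates over $\{w\in\Pi:w\le w_0\}$. There is a rational minimizer, and averaging it over $G'$ gives an invariant one, $w^*$. By minimality, $w^*$ is a rational convex combination of points of $\mathcal P$. By Step 1, for arbitrarily large $M$ there are $M$ disjoint essential spheres of total weight $Mw^*$.

\step{Step 3: Invariance.}
Normalize this family. Each compression splits a sphere into two spheres, exactly one of which is essential, and we keep that one. No move increases a coordinate of the weight, and by minimality none decreases one. We obtain a normal surface of weight $Mw^*$ consisting of $M$ essential spheres.

A normal surface is determined up to normal isotopy by its weight. Since $w^*$ is invariant, we can realize the surface invariantly, by choosing its points, arcs and discs in one simplex of each orbit. The group permutes the $M$ nested spheres and preserves their order, so each is invariant. The inequality follows from $w^*\le w_0$.
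\end{proof}

By (T1) every shell contains an essential PL sphere. Taking $X=\emptyset$, we see that every fine model has an invariant ball between the hole and the hull of a given shell. By (T3), $G'$ acts on this ball by rotations.

\subsection{The key lemma}
Fix $x_0\in L$ and a shell $W^0$ about $x_0$. For each fine model let $Q$ be an invariant ball between the hole and the hull of $W^0$, and let $L'\subset Q$ be the axis of rotation. Thus $\pi_1(Q\setminus L')=\Z$. All further shells will have their hulls in the hole of $W^0$.

A path in $Q\setminus L'$ from $z$ to $gz$, $g\ne1$, turns through a nonzero angle, and its translates turn through the same angle. Concatenating them gives:
\begin{equation}\label{wind}
\parbox{0.8\textwidth}{a path-connected subset of $Q\setminus L'$ that is invariant under some $g\in G'\setminus\{1\}$ contains a loop essential in $Q\setminus L'$.}
\end{equation}
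An invariant essential sphere $S$ meets $L'$ in exactly two points, its \emph{poles}. By \eqref{wind}, $\pi_1(S\setminus L')$ injects into $\pi_1(Q\setminus L')$.

\begin{lemma}\label{key}
Let $W$ be a shell about $x$, let $Z$ be a compact and relatively open subset of $L\cap\ov W$, and let $O$ be a neighborhood of $Z$. There is a neighborhood $N$ of $Z$ such that every fine model has an invariant essential sphere $S\subset W$ with the following property. If a loop in $S\setminus(O\cup L')$ is null-homotopic in $Q\setminus L'$, then it is null-homotopic in $\ov W\setminus(N\cup L')$.
\end{lemma}

The point is that $N$ does not depend on the model.

\begin{proof}
\step{Step 1: A coarse surface.}
Choose a compact polyhedral $3$-manifold $P'\subset V$ with $f(Z)\subset\inte P'$ such that $P=f^{-1}(P')$ lies in $O$ and misses $(L\cap\ov W)\setminus Z$. We may take $\partial P'$ transverse to the two spheres bounding $f(W)$. Then
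\[
T=\partial P\cap\ov W
\]
is a compact invariant surface disjoint from $L$. There is $n_1\ge1$ such that any disjoint circles in $T$, none bounding a disc, fall into at most $n_1$ parallel classes. Choose a shell $W_1\Subset W$ containing the cube boundaries $S_t=\{|z-x|_\infty=t\}$ for all $t$ in a compact interval $I$ of positive length.

\step{Step 2: A fine grid.}
Take $\Lambda_0$ from Lemma~\ref{loops} for a compact neighborhood of $f(\ov W)$. Consider a cubical grid of small mesh $\delta$ in the target, and let $N_\delta$ be the union of its cubes within distance $10\Lambda_0\delta$ of $\Gamma$. By a \emph{square} we mean a face in the frontier of $N_\delta$ that meets $f(\ov W)$.

By Lemma~\ref{loops}, the boundary of each square $\sigma$ lies in a connected subgraph $X_\sigma$ of the grid which contains a loop with nontrivial monodromy. It has at most $n_0$ edges, all at distance between $\delta$ and $n_0\delta$ from $\Gamma$, where $n_0$ is independent of $\delta$.

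For an edge $e$ let $\ell(e)$ be the total length of its $d$ lifts. Put $\lambda(y)=\sum_{f(z)=y}\|Df(z)^{-1}\|$. Quasiregularity gives $\int_E\lambda^3\le d^2K|f^{-1}(E)|$ for measurable $E\subset V\setminus\Gamma$. For almost every translate of the grid, the local inverses of $f$ are absolutely continuous on the edges that miss $\Gamma$, and $\ell(e)^3\le\delta^2\int_e\lambda^3$. Averaging over translates, we find one for which
\[
\sum_{e\subset\bigcup_\sigma X_\sigma}\ell(e)^3\le 3d^2K\,\big|f^{-1}(\{0<\dist(\cdot,\Gamma)\le(n_0+1)\delta\})\big|.
\]
The right side tends to $0$ with $\delta$, and each $X_\sigma$ has at most $n_0$ edges. So we can fix $\delta$ and the grid with
\begin{equation}\label{kappa}
\frac{2}{|I|}\sum_{e\subset X_\sigma}\ell(e)\le\kappa:=\frac1{10n_1}\qquad\text{for every square }\sigma.
\end{equation}
We also take $\delta$ so small that $T$ misses $f^{-1}(N_\delta)$ and $X:=\bigcup_\sigma f^{-1}(X_\sigma)$, and that squares meeting $f(W_1)$ lie in $f(W)$. Set $N=\inte(P\cap f^{-1}(N_\delta))$. For fine models, $G'=G$ and $f$ is PL near $T$, $X$ and the lifted squares. In particular these sets miss $L'$.

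\step{Step 3: Invariant spheres.}
We have $\int_I\#(S_t\cap f^{-1}(e))\,dt\le\ell(e)$. Hence there are finitely many $S_{t_1},\dots,S_{t_k}$, each meeting $X$ in a finite set of non-vertices, whose mean number of points on $f^{-1}(e)$ is at most $2\ell(e)/|I|$ for each edge $e$.

We make each of these spheres PL in the model without increasing these numbers. By (T1), applied off the finite set $S_t\cap X$, we may move $S_t$ slightly to a sphere $S'$ that is PL except at those points and has no other points on $X$. Around each such point $p$ take a tiny PL ball $b_p$ that meets $X$ in an unknotted arc and has boundary transverse to $S'$. Each boundary circle of the large component of $S'\setminus\bigcup_p b_p$ bounds a small disc in $S'$, and only one of these discs contains a given $p$. The other circles on $\partial b_p$ have linking number zero with the edge, so they do not separate the two points of $X\cap\partial b_p$. Cap each circle by the disc in $\partial b_p$ that avoids the first of these two points, pushing the caps into $b_p$ to make them disjoint. The resulting essential PL sphere meets $X$ at most once near each $p$.

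Proposition~\ref{average}, applied in $W_1$, and \eqref{kappa} now give disjoint invariant essential spheres $\Sigma_1,\dots,\Sigma_M$, numbered from the inside out, with $M>10n_1$ and
\begin{equation}\label{few}
\#\{i:\Sigma_i\cap f^{-1}(X_\sigma)\ne\emptyset\}\le\kappa M\qquad\text{for every square }\sigma.
\end{equation}

Put them in general position with respect to $T$ and the lifted squares. We may assume that
\begin{equation}\label{clean}
\text{no intersection circle bounds a disc in $T$ or in a lifted square.}
\end{equation}
Indeed, an innermost such disc is disjoint from its translates, because $G'$ is free there. Compress along all of these discs. The sphere concerned splits into spheres that are permuted by $G'$, an odd number of them essential. The essential ones are nested, hence invariant, and we keep one. This lowers the number of circles, preserves \eqref{few}, and keeps the spheres in $W$.

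\step{Step 4: Choice of the sphere.}
For each parallel class of circles of $T\cap\bigcup_i\Sigma_i$, record the least and the greatest index of a sphere containing a circle of that class. There are at most $2n_1$ recorded indices, and $2n_1(2\kappa M+1)<M$. So some index $i$ differs from all of them by more than $\kappa M$. Put $S=\Sigma_i$.

We claim that \emph{a circle $c$ of $S\cap T$ that is null-homotopic in $Q\setminus L'$ is null-homotopic in $\ov W\setminus(N\cup L')$.}

Let $m_-<i<m_+$ be the indices recorded for the class of $c$, and let $\mathcal R$ be the region between $\Sigma_{m_-}$ and $\Sigma_{m_+}$. By \eqref{clean} there is an annulus $A\subset T$, with core parallel to $c$, properly embedded in $\mathcal R$ and joining its two boundary spheres. It cuts $\mathcal R$ into two balls. The circles of $\partial A$ are null-homotopic in $Q\setminus L'$, so neither separates the poles of its sphere. Some subarc of $L'$ crosses $\mathcal R$, and it lies in one of the two balls, say $b'$. Then $\partial b'$ contains all four poles. Hence the other ball $b$ misses $L'$.

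The set $S\cap A$ is a nonempty union of cores of $A$, each bounding a disc in $S\setminus L'$. Let $D$ be an innermost such disc. It is properly embedded in $b$ or in $b'$. In $b'$ it would separate $\Sigma_{m_-}$ from $\Sigma_{m_+}$ and therefore meet $L'$. So $D\subset b$.

Suppose $D$ meets a lift of a square $\sigma$. By \eqref{clean} it meets the boundary of that lift, hence a component $\widetilde X$ of $f^{-1}(X_\sigma)$. This connected set misses $T$. By \eqref{few} and the choice of $i$ it also misses $\Sigma_{m_\pm}$. Thus $\widetilde X\subset b$. But $X_\sigma$ has nontrivial monodromy, so $\widetilde X$ is invariant under some $g\ne1$. Since $b$ is a ball in $Q\setminus L'$, this contradicts \eqref{wind}.

So $D$ misses the frontier of $f^{-1}(N_\delta)$. As $\partial D\subset T$, it misses $f^{-1}(N_\delta)$ altogether. The circle $c$ is null-homotopic in $T\cup D$, which proves the claim.

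\step{Step 5: Conclusion.}
Let $\alpha$ be a loop as in the statement. It lies in the closure $S^\circ$ of a component of $S\setminus P$, and it is null-homotopic in $S\setminus L'$. Attaching to $S^\circ\setminus L'$ those complementary discs that contain no pole gives a $\pi_1$-injective subsurface of $S\setminus L'$. Hence, in $S^\circ\setminus L'$, the loop $\alpha$ is a product of conjugates of the boundary circles of these discs. The claim applies to each of these circles, and $S^\circ$ misses $N$.
\end{proof}

\subsection{Proof of the tameness theorem}
\begin{proof}[Proof of Theorem~\ref{tame}]
We verify the hypothesis of (T4) at $f(x_0)$. The shell $W^0$ may be taken arbitrarily small. Parametrize $L$ by $\beta:\R\to L$ with $\beta(0)=x_0$ and with $\beta([-3,3])$ in the hole of $W^0$. Choose shells $W^1$ about $x_0$ and $W^2$ about $\beta(2)$ with disjoint hulls, such that the hull of $W^1$ meets $L$ only in $\beta((-1,1))$. Choose $\eta\in(0,1)$ with $\beta([2-\eta,2+\eta])$ in the hole of $W^2$. Let $O_1$ be the image of the hole of $W^1$.

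A null-homologous loop in $O_1\setminus\Gamma$ has trivial monodromy and lifts to a loop $\gamma$. For a fine model let $Q_1$ be an invariant ball between the hole and the hull of $W^1$. The given loop bounds a compact chain over which $G'=G$. So it is null-homologous in $(Q_1\setminus L')/G'$, whose fundamental group is $\Z$. Hence $\gamma$ is null-homotopic in $Q_1\setminus L'$.

Call a closed set $J\subset L$ \emph{cleared} if it has a neighborhood $N$ such that $\gamma$ is null-homotopic in $Q\setminus(L'\cup N)$ for all fine models. It suffices to show that $L$ is cleared, for then $\gamma$ is null-homotopic off $L$ in the hull of $W^0$, and we can project by $f$.

\step{Step 1: Pushing across a shell.}
Let $J$ be cleared, with neighborhood $N$. Let $W$ be a shell with hole $H$ whose hull misses $\gamma$. Let $Z\subset J$ be compact and relatively open in $L\cap\ov W$. We claim that every closed subset of
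\[
(J\setminus\ov W)\cup Z\cup(L\cap H)
\]
is cleared.

Shrink $N$ slightly to allow for general position, and apply Lemma~\ref{key} with $O=N$, obtaining $N_1$ and $S$. Make a null-homotopy of $\gamma$ in $Q\setminus(L'\cup N)$ transverse to $S$. Each outermost circle in the preimage of $S$ maps to a loop to which Lemma~\ref{key} applies. Redefine the null-homotopy inside these circles accordingly. Its old part lies outside $S$ and misses $N$, and its new part lies in $\ov W\setminus N_1$. So it misses $L'$ and the open set $(N\setminus\ov W)\cup(N\cap N_1)\cup H$, which does not depend on the model.

\step{Step 2: Sweeping along the curve.}
Put
\[
J_s=\beta\big((-\infty,s]\cup[\max(1,s+\eta),\infty)\big).
\]
The set $J_{-1}$ is cleared, since $Q_1$ lies in the hull of $W^1$. By Lemma~\ref{cube} there is $\tau\in(0,\eta)$ such that each $\beta(s)$, $s\in[-1,2]$, has a shell $W$ with these properties: its hull misses $\gamma$ and meets $L$ only in $\beta((s-\eta,s+\eta))$, and its hole contains $\beta([s,s+\tau])$. Apply Step 1 with $Z=\ov W\cap\beta((-\infty,s])$. It shows that if $J_s$ is cleared, then so is $J_{s+\tau}$.

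Hence $J_s$ is cleared for some $s\in[2-\eta,2]$. The remainder $L\setminus J_s$ lies in the hole of $W^2$. A last application of Step 1, with $W=W^2$ and $Z=L\cap\ov{W^2}$, clears $L$.
\end{proof}

\begin{corollary}\label{spheres}
For $y\in\Gamma$ near a given point and small $r$, there is a sphere $S\subset B(y,\Lambda r)\setminus\ov B(y,r)$ that encloses $y$, meets $\Gamma$ in exactly two points, crosses $\Gamma$ there, and is locally polyhedral elsewhere.
\end{corollary}
\begin{proof}
In a flattening chart for $\Gamma$, covering space theory identifies $f$ topologically with $w_d$. So $G$ is itself PL for a suitable local PL structure. Lemma~\ref{cube} and Proposition~\ref{average}, with $G'=G$, give an invariant essential sphere in the shell with radii $r$ and $\Lambda r$. Take its image and apply (T1) off $\Gamma$.
\end{proof}

\section{Quasiconformal straightening}\label{secqc}

\subsection{Sleeves and bridges}
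Fix $y_0\in\Gamma$ and a neighborhood $Y\subset V$ with $(Y,Y\cap\Gamma)\cong(\R^3,\{0\}\times\R)$. By Lemma~\ref{bt} and \cite[Theorem 4.9]{TV}, a subarc around $y_0$ has a quasisymmetric parametrization $h$ with $h(0)=y_0$ and with distortion function depending only on $K$ and $d$. In this section parameters $t,p$ are near $0$ and scales $s,\ell$ are small. All constants and finite lists depend only on $K$, $d$ and the indicated ratios of scales. Put
\[
\rho(t,s)=\diam h([t-s,t+s]),\qquad\mathcal N(s)=\bigcup_tB(h(t),\rho(t,s)).
\]
By quasisymmetry, $|h(t)-h(t')|\simeq\rho(t,|t-t'|)$. Also $\rho(t,s)\simeq\rho(t',s')$ when $s\simeq s'$ and $|t-t'|\lesssim s$, and $\rho(t,as)/\rho(t,s)\to0$ uniformly as $a\to0$.

A \emph{sleeve} over an interval $I$ with \emph{widths} $(s_1,s)$ is a PL embedding $\Theta:S^1\times I\to Y\setminus\mathcal N(s_1)$ such that
\[
|\Theta(\theta,t)-h(t)|<\rho(t,s)
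\]
and each circle $\Theta(S^1\times\{t\})$ represents the positive generator of $H_1(Y\setminus\Gamma;\Z)$.

Coning each end circle to the corresponding point of $\Gamma$ gives a $2$-cycle. A point is \emph{inside} or \emph{outside} $\Theta$ according as its winding number modulo $2$ with respect to this cycle is $1$ or $0$. The straight-line homotopy deforms the cycle into $\Gamma$ within $\mathcal N(s)$, so points off $\mathcal N(s)$ are outside. The curve $\Gamma$ has intersection number $\pm1$ with each end cone. So the points of $B(h(t),\rho(t,s_1))$ are inside whenever $t\in I$ is farther than a large multiple of $s$ from the ends of $I$.

A \emph{lattice similarity at $(p,s)$} is a map $y\mapsto2^j(y+v)$, $j\in\Z$, $v\in\Z^3$, with $2^j\simeq\rho(p,s)$ and $|2^jv-h(p)|\lesssim2^j$. A family of PL maps or polyhedra indexed by pairs $(p,s)$ has \emph{finite type} if its members, with parameter intervals normalized, are images of members of a finite list under lattice similarities. Boundedly many neighboring members of comparable scales then form only finitely many configurations up to similarity.

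\begin{lemma}\label{short}
For each $b>0$ there are $a>0$ and a finite type family of sleeves over the intervals $[p-\ell,p+\ell]$ with widths $(a\ell,b\ell)$.
\end{lemma}
\begin{proof}
Consider the embeddings $k:\R\to\R^3$ with the same distortion function as $h$, with $k(0)=0$ and $\diam k([-1,1])=1$, such that some $F\in\mathcal F(K,d)$ is totally ramified over $k(\R)$. Let $\mathcal H$ consist of the maps $\lambda k+v$ with $1\le\lambda\le2$ and $v\in[0,1]^3$. By Lemma~\ref{blow}, $\mathcal H$ is compact. By the same lemma, the curves $t\mapsto h(p+\ell t)$, normalized by suitable lattice similarities, approach $\mathcal H$ as $\ell\to0$, uniformly in $p$.

Each curve in $\mathcal H$ is locally flat, by Theorems~\ref{cyclic} and~\ref{tame} applied to $F$. By (T1) it has a sleeve over $[-1,1]$ with outer width $b/2$ and some positive inner width. With slightly worse widths, the same sleeve serves all nearby curves. Finitely many such neighborhoods cover $\mathcal H$.
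\end{proof}

\begin{lemma}\label{bridge}
There are constants $C_1<C_2$ with the following property. Let $\Theta,\Theta'$ be sleeves over $[p-C_2s,p+C_2s]$ with widths $(s_1,s)$ and $(s_3,s_2)$, where $s_2\le s_1$. Then there is a PL annulus in $B(h(p),\rho(p,C_1s))$ whose boundary is $\Theta(S^1\times\{p\})\cup\Theta'(S^1\times\{p\})$ and whose interior misses both sleeves.

The interior of any such annulus, called a \emph{bridge}, is inside $\Theta$ and outside $\Theta'$. In particular a bridge misses $\mathcal N(s_3)$. If the sleeves have finite type, the bridges can be chosen of finite type.
\end{lemma}
\begin{proof}
Take $S$ from Corollary~\ref{spheres} with $y=h(p)$ and $r=\rho(p,s)$, in general position with the two disjoint sleeves. If $C_2$ is large, $S$ separates the middle circle of each sleeve from its ends, so it meets each sleeve in at least one core circle. An intersection circle is essential in its sleeve if and only if it is essential in $S\setminus\Gamma$, since both conditions say that it is nonzero in $H_1(Y\setminus\Gamma;\Z)$. Hence $S\setminus\Gamma$ contains an annulus from a core of $\Theta$ to a core of $\Theta'$ whose interior meets the sleeves only in inessential circles.

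Remove these circles by exchanging discs, starting with innermost discs on the sleeves. Then slide the two ends, in collars of the sleeves, to the prescribed circles. These changes take place near the parts of the sleeves over an interval of length $\lesssim s$ about $p$. This determines $C_1$.

Enlarge $C_2$ so that the end cones are far from the ball. In the ball, $\Theta'$ is inside $\Theta$ and $\Theta$ is outside $\Theta'$. The second assertion follows because the interior of a bridge is connected and misses both cycles. Finally, after enlarging $C_1$ and $C_2$, we may replace the ball by a union of lattice cubes. The conditions defining a bridge then involve only a configuration of finite type, and we fix one bridge for each configuration that occurs.
\end{proof}

\begin{lemma}\label{long}
There is $C_3$ such that for every small $\ell$ there is a sleeve over a fixed interval about $0$ with widths $(\ell/C_3,C_3\ell)$. The restrictions of these sleeves to the intervals $[j\ell,(j+1)\ell]$ have finite type.
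\end{lemma}
\begin{proof}
Use Lemma~\ref{short} over $[(j-1)\ell,(j+1)\ell]$, with widths $(a\ell,b\ell)$ for even $j$ and $(a'\ell,a\ell)$ for odd $j$. Keep the part of the $j$th sleeve over $[(j-\frac12)\ell,(j+\frac12)\ell]$, and join consecutive parts by bridges at the points $(j+\frac12)\ell$. If $b$ is small, nonconsecutive parts are disjoint, and the bridges lie in disjoint balls that meet only the two adjacent parts. The union is an embedded annulus. Parametrize it, giving each bridge a fixed fraction of a parameter interval.
\end{proof}

\subsection{Proof of the factorization theorem}

\begin{proposition}\label{straight}
There is a $K_1(K,d)$-quasiconformal embedding $\psi$ of a cylinder $\{(z,t):|z|<\ell,\ |t|<\ell\}$ into $V$ such that $\psi(0)=y_0$ and $\psi^{-1}(\Gamma)$ is the axis.
\end{proposition}
\begin{proof}
\step{Step 1: The skeleton.}
Let $q_0$ and $q$ be large integers and put $\ell_m=q^{-m}$. For $m\ge m_0$, with $m_0$ large, let $\Theta_m$ be the sleeve of Lemma~\ref{long} at scale $\ell_m/q_0$. For $q\ge C_3^2$, the outer width of $\Theta_{m+1}$ is at most the inner width of $\Theta_m$. Join $\Theta_m$ to $\Theta_{m+1}$ by a bridge at each $p\in\ell_m\Z$ with $|p|\le\ell_{m_0}$.

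For large $q_0$, the bridges of one generation are disjoint. They lie inside $\Theta_m$ and outside $\Theta_{m+1}$, so they meet other sleeves and bridges only in their boundary circles.

In cylindrical coordinates $(\theta,r,t)$, tile $\{0<r\le\ell_{m_0},\ |t|\le\ell_{m_0}\}$ by the rectangles
\[
R=[\ell_{m+1},\ell_m]\times[p,p+\ell_m],\qquad p\in\ell_m\Z.
\]
The solid tori $S^1\times R$ are all similar. Define $\psi(\theta,\ell_m,t)=\Theta_m(\theta,t)$, and extend over the radial sides by parametrizing the bridges. This embeds the union of the tori $S^1\times\partial R$ in $Y\setminus\Gamma$, and the restrictions to these tori have finite type.

\step{Step 2: The solid tori.}
The torus $\psi(S^1\times\partial R)$ lies in $Y\setminus\Gamma\cong S^1\times\R^2$ and carries a generator of the fundamental group. It is compressible and lies in no ball. Since $S^1\times\R^2$ is irreducible, it bounds a solid torus $\widehat R\subset Y\setminus\Gamma$. A nonseparating simple closed curve on $\partial\widehat R$ is a meridian exactly when it vanishes in $H_1(Y\setminus\Gamma;\Z)$.

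Every other point of the embedded skeleton is joined to $\Gamma$ by a path in the skeleton that avoids $\partial\widehat R$, so it lies outside $\widehat R$. Therefore the interiors of the $\widehat R$ are distinct components of the complement of the skeleton.

\step{Step 3: Untwisting.}
Let $\tau(R)\in\Z$ be the class of $\psi(\{\theta\}\times\partial R)$ in $H_1(Y\setminus\Gamma;\Z)$. By finite type, $|\tau(R)|\le\tau_0$ for a constant $\tau_0$. Each $R$ has an outer side $e$ at $r=\ell_m$. Its inner side consists of the outer sides $e_1,\dots,e_q$ of $q$ rectangles of the next generation.

Precompose $\psi$ with $n(e)$ Dehn twists on each annulus $S^1\times e$. With consistent orientations, $\tau(R)$ becomes
\[
\tau(R)+n(e)-n(e_1)-\dots-n(e_q).
\]
Put $n(e)=0$ in the first generation, and inductively divide $\tau(R)+n(e)$ among $e_1,\dots,e_q$ as evenly as possible. Then all the new classes vanish. Since $|n(e_i)|\le(\tau_0+|n(e)|)/q+1$, we have $|n(e)|\le\tau_0+2$ throughout. So the boundary maps still have finite type.

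\step{Step 4: Extension.}
Each boundary map now preserves meridians and extends to a PL homeomorphism $S^1\times R\to\widehat R$. We fix one extension for each type. Up to similarities, the extensions are uniformly bi-Lipschitz. Put $\psi(0,t)=h(t)$ on the axis.

The resulting map is injective by Step 2. It is continuous because $\widehat R$ lies within $C\rho(p,\ell_m)$ of $h(p)$. It is thus an embedding of the open cylinder, and it is uniformly quasiconformal off a closed set of $\sigma$-finite area. Such sets are removable \cite[Theorem 35.1]{V71}. Reflecting in $t$ if necessary, we make $\psi$ sense-preserving.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S_f$ be the set of branch points that are not interior points of an arc of constant index. By Theorem~\ref{cyclic} it is closed and totally disconnected, and (S) holds near every $x\in\Bf\setminus S_f$. Let $\psi$ be given by Proposition~\ref{straight} at $f(x)$, and let $V_0$ be its image.

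Both $f$ and $\psi\circ w_d$ are connected $d$-sheeted coverings of $V_0\setminus\Gamma$, whose fundamental group is $\Z$. So they differ by a homeomorphism $\phi$. It extends across the branch curves, since both maps are proper and one-to-one over $\Gamma$. This gives \eqref{fact}. Off the axis, $\phi^{-1}$ is locally $f^{-1}\circ\psi\circ w_d$, and the axis is removable. Hence $\phi$ is quasiconformal with dilatation depending only on $K$ and $d$.

By a theorem of Martio \cite[III.5]{R}, the least local index on a nondegenerate continuum is at most $n^{n-1}K$. Thus $d\le9K$, and the bounds depend only on $K$. At points outside $\Bf$ the factorization holds with $d=1$. Finally, a branch point at which \eqref{fact} holds is clearly interior to an arc of constant index.
\end{proof}

\section{Geometric applications}\label{secapp}

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary~\ref{continua}]
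Every nonempty open subset of $E$ contains a nondegenerate continuum. By Theorem~\ref{cyclic}, this continuum meets the open part of $\Bf$ that is a $1$-manifold, so it contains a subarc of that part. Near an interior point of the subarc, $E$ coincides with $\Bf$. In the quasiregular case this is a winding point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{countable}]
Let $\Delta$ be a Sierpi\'nski gasket in a plane through the origin, with $0\notin\Delta$. Let $\Delta_j\subset\Delta$ be finite and $1/j$-dense, and put $E=\{0\}\cup\bigcup_j2^{-j}\Delta_j$. Suppose $E\subset\Bf$ with $f$ quasiregular. Apply Lemma~\ref{blow} to suitable multiples of $f(2^{-j}x)-f(0)$, with $f$ restricted to a normal neighborhood of $0$. By (b), the limit has $\Delta$ in its branch set. This contradicts Corollary~\ref{continua}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dense}]
Let $2\le i(x,f)\le4$, and suppose that some normal neighborhood $U$ of $x$, of degree $i(x,f)$, contains no winding point. Then $\Bf\cap U$ has dimension zero, and so does its image \cite[Corollary 2.3]{CH}. By \cite[Theorem 1]{AP}, the local monodromy group of a proper branched covering is perfect wherever the branch values have local dimension less than $n-2$. Here this group is a subgroup of the solvable group $S_4$, so it is trivial. This contradicts $x\in\Bf$.
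\end{proof}

\subsection{Examples}
\begin{example}\label{exHR}
Heinonen and Rickman \cite{HR} constructed a quasiregular map of $S^3$ whose branch set contains Antoine's necklace. The necklace is wild near each of its points, so none of them is a winding point. Thus $S_f$ can contain a wild Cantor set.
\end{example}

\begin{example}\label{exhigh}
For $\alpha<1$ close to $1$, there is a quasiconformal map $\chi$ of $\R^3$ that takes the axis onto an $\alpha$-snowflake curve $\Gamma_0$ and satisfies $\|D\chi(z,t)\|\simeq|z|^{\alpha-1}$; see \cite{DT,BH}. Since $w_2$ preserves $|z|$, the quasiregular map $g=\chi\circ w_2\circ\chi^{-1}$ satisfies $\|Dg\|\simeq1$. Hence $g\times\mathrm{id}$ is quasiregular in $\R^n$ for $n\ge4$. Its branch set is $\Gamma_0\times\R^{n-3}$, no open subset of which is quasisymmetrically equivalent to an open subset of $\R^{n-2}$ \cite{Tu,V81}. So \eqref{fact} fails at every branch point.
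\end{example}

\begin{thebibliography}{99}
\bibitem{AP} M. Aaltonen and P. Pankka, \emph{Local monodromy of branched covers and dimension of the branch set}, Ann. Acad. Sci. Fenn. Math. 42 (2017).
\bibitem{Bi} R. H. Bing, \emph{Locally tame sets are tame}, Ann. of Math. 59 (1954).
\bibitem{BH} M. Bonk and J. Heinonen, \emph{Smooth quasiregular mappings with branching}, Publ. Math. IH\'ES 100 (2004).
\bibitem{Ca} J. W. Cannon, \emph{ULC properties in neighbourhoods of embedded surfaces and curves in $E^3$}, Canad. J. Math. 25 (1973).
\bibitem{Car} L. Carleson, \emph{The extension problem for quasiconformal mappings}, in Contributions to Analysis, Academic Press, 1974.
\bibitem{CH} P. T. Church and E. Hemmingsen, \emph{Light open maps on $n$-manifolds}, Duke Math. J. 27 (1960).
\bibitem{DT} G. David and T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999).
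\bibitem{D} M. J. Dunwoody, \emph{An equivariant sphere theorem}, Bull. London Math. Soc. 17 (1985).
\bibitem{FS} M. Freedman and M. Starbird, \emph{The geometry of the Bing involution}, arXiv:2209.07597.
\bibitem{GW} C.-Y. Guo and M. Williams, \emph{The canonical induced metric for topological branched coverings and geometric applications}, arXiv preprint (first version 2015).
\bibitem{Ha} D. H. Hamilton, \emph{Mapping theorems}, arXiv:math/0509703.
\bibitem{H} J. Heinonen, \emph{The branch set of a quasiregular mapping}, Proc. ICM Beijing 2002, Vol. II.
\bibitem{HR} J. Heinonen and S. Rickman, \emph{Quasiregular maps $S^3\to S^3$ with wild branch sets}, Topology 37 (1998).
\bibitem{HS} J. Heinonen and S. Semmes, \emph{Thirty-three yes or no questions about mappings, measures, and metrics}, Conform. Geom. Dyn. 1 (1997).
\bibitem{HY} J. Heinonen and S. Yang, \emph{Strongly uniform domains and periodic quasiconformal maps}, Ann. Acad. Sci. Fenn. Ser. A I Math. 20 (1995).
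\bibitem{JR} W. Jaco and J. H. Rubinstein, \emph{PL equivariant surgery and invariant decompositions of $3$-manifolds}, Adv. Math. 73 (1989).
\bibitem{LP} R. Luisto and E. Prywes, \emph{Open and discrete maps with piecewise linear branch set images are piecewise linear maps}, J. London Math. Soc. 103 (2021).
\bibitem{MRV} O. Martio, S. Rickman and J. V\"ais\"al\"a, \emph{Topological and metric properties of quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I 488 (1971).
\bibitem{MS} O. Martio and U. Srebro, \emph{On the local behavior of quasiregular maps and branched covering maps}, J. Analyse Math. 36 (1979).
\bibitem{MSV} O. Martio, U. Srebro and J. V\"ais\"al\"a, \emph{Normal families, multiplicity and the branch set of quasiregular maps}, Ann. Acad. Sci. Fenn. Math. 24 (1999).
\bibitem{MY} W. H. Meeks III and S.-T. Yau, \emph{Topology of three-dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980).
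\bibitem{Mo} E. E. Moise, \emph{Geometric Topology in Dimensions 2 and 3}, Springer, 1977.
\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Examples of transformation groups}, Proc. Amer. Math. Soc. 5 (1954).
\bibitem{MB} J. W. Morgan and H. Bass (eds.), \emph{The Smith Conjecture}, Academic Press, 1984.
\bibitem{N} V. A. Nicholson, \emph{1-FLG complexes are tame in $3$-manifolds}, General Topology Appl. 2 (1972).
\bibitem{P} J. Pardon, \emph{Smoothing finite group actions on three-manifolds}, Duke Math. J. 170 (2021).
\bibitem{R} S. Rickman, \emph{Quasiregular Mappings}, Springer, 1993.
\bibitem{Tu} P. Tukia, \emph{A quasiconformal group not isomorphic to a M\"obius group}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981).
\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Quasisymmetric embeddings of metric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. 5 (1980).
\bibitem{V66} J. V\"ais\"al\"a, \emph{Discrete open mappings on manifolds}, Ann. Acad. Sci. Fenn. Ser. A I 392 (1966).
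\bibitem{V71} J. V\"ais\"al\"a, \emph{Lectures on $n$-Dimensional Quasiconformal Mappings}, Lecture Notes in Math. 229, Springer, 1971.
\bibitem{V81} J. V\"ais\"al\"a, \emph{Quasisymmetric embeddings in Euclidean spaces}, Trans. Amer. Math. Soc. 264 (1981).
\bibitem{Yu} C. X. Yu, \emph{Branched covers of spheres without quasiregular representatives}, arXiv:2612.30280.
\end{thebibliography}

\end{document}
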